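# The subadditivity conjecture for symplectic capacities is false for covers and true for regular partitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akopyan, Karasev and Petrov conjectured that the symplectic capacity of a convex body is at most the sum of the capacities of any finitely many convex bodies that cover it. We disprove this in every dimension $2n\ge4$, for all normalized capacities at once: two linear symplectic cylinders of capacity $\pi$ can cover a centrally symmetric convex symplectic ball of capacity greater than $2\pi$. We also prove the conjectured inequality for the Ekeland–Hofer–Zehnder capacity for a class of covers that includes all Voronoi and power partitions. Both results come from studying how the interleaving of closed curves, introduced by Balitskiy, Mitrofanov and Polyanskii, affects symplectic area.

## 1. Introduction

Equip $\mathbb R^{2n}=\mathbb C^n$ with $\omega(u,v)=\operatorname{Im}\sum_j\bar u_jv_j$. A *convex body* is a compact convex set with nonempty interior. A *normalized capacity* is a function $c$ on subsets of $\mathbb R^{2n}$ that is monotone under inclusion, is invariant under symplectomorphisms of $\mathbb R^{2n}$, and satisfies
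$$c(tU)=t^2c(U)\quad(t>0),\qquad c(\{|z|\le1\})=c(\{|z_1|\le1\})=\pi .$$
Examples are the Gromov width, the Hofer–Zehnder capacity, the first Ekeland–Hofer capacity, the displacement energy and the cylindrical capacity. The second and third agree on convex bodies. Their common value is denoted $c_{\rm EHZ}$, and it is continuous in the Hausdorff metric.

Motivated by Bang's plank problem, Akopyan, Karasev and Petrov posed the following in 2014.

**Subadditivity conjecture** [AKP, Conjecture 1.1]. *There is a symplectic capacity $c$ such that, whenever a convex body $X\subset\mathbb R^{2n}$ is covered by convex bodies $X_1,\dots,X_N$,*
$$c(X)\le\sum_{i=1}^N c(X_i).\tag{1}$$

They singled out the Hofer–Zehnder capacity and the displacement energy. They also stated a weaker conjecture for the Hofer–Zehnder capacity, in which the covering sets are convex symplectic cylinders [AKP, Conjecture 4.2]. The version for $c_{\rm EHZ}$ is restated in [HK, Conjecture 1.7] and [I, Conjecture 1.10].

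### Previous results

For $n=1$, inequality (1) is subadditivity of area. Ball's plank theorem [B1] and his complex plank theorem [B2] are consequences of the cylinder conjecture, and so gave evidence for it [AKP].

Inequality (1) was proved for a round ball cut by a hyperplane in [AKP]. Haim-Kislev [HK, Theorem 1.8] proved it for $c_{\rm EHZ}$ when an arbitrary convex body is cut by a hyperplane, and hence for partitions obtained by successive hyperplane cuts. Irie [I] extended the hyperplane-cut inequality to nonconvex compact sets, with the convex hulls of the two parts on the right-hand side. To our knowledge these are the strongest general results, and no counterexample with convex sets was known.

### New results

Both conjectures are false, whichever normalized capacity is chosen.

**Theorem A.** *Let $n\ge2$. For every sufficiently small $\varepsilon>0$ there are linear symplectic images $Z_+,Z_-$ of the cylinder $\{|z_1|\le1\}$ and a compactly supported Hamiltonian diffeomorphism $\Phi$ of $\mathbb R^{2n}$ such that*
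$$X=\Phi\bigl(\{|z|^2\le2+\varepsilon^3\}\bigr)$$
*is a smooth, strictly convex, centrally symmetric body contained in $Z_+\cup Z_-$. Consequently, for every normalized capacity $c$,*
$$c(X)=2\pi+\pi\varepsilon^3>c(Z_+)+c(Z_-)\ge c(X\cap Z_+)+c(X\cap Z_-).$$
*Moreover, $\Phi\to\mathrm{id}$ in $C^\infty$ as $\varepsilon\to0$.*

The dimension $4$ and the number of covering sets are the smallest possible. The failure does not come from the disagreement of capacities on convex bodies found in [HKO], since all normalized capacities agree on $X$ and on $Z_\pm$.

On the other hand, (1) holds well beyond hyperplane cuts.

**Theorem B.** *Let $X\subset\mathbb R^{2n}$ be a convex body. Let $\Gamma$ be a directed graph on $\{1,\dots,N\}$, without self-loops, in which every vertex has an outgoing edge. To each edge $i\to j$ assign a convex function $g_{ij}:\mathbb R^{2n}\to\mathbb R$, and assume that for every directed cycle $i_1\to\dots\to i_k\to i_1$,*
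$$g_{i_1i_2}+g_{i_2i_3}+\dots+g_{i_ki_1}\le0\quad\text{on }X.\tag{2}$$
*Then the sets*
$$X_i=\{x\in X:\ g_{ij}(x)\le0\text{ for all edges }i\to j\}$$
*cover $X$. If they have nonempty interiors, then*
$$c_{\rm EHZ}(X)\le\sum_i c_{\rm EHZ}(X_i).$$

A *convex partition* of $X$ is a family of convex bodies with union $X$ and pairwise disjoint interiors. It is *regular* if it consists of the full-dimensional sets among $\{x\in X:\ell_i(x)=\max_j\ell_j(x)\}$, for some distinct affine functions $\ell_1,\dots,\ell_N$. Voronoi partitions, and more generally power partitions, are regular.

**Corollary C.** *Inequality (1) holds for $c_{\rm EHZ}$ for every regular partition of a convex body, and for every convex partition into at most three pieces.*

Successive hyperplane cuts do not produce even the partition by three half-hyperplanes meeting at angles of $120^\circ$. Corollary C is a symplectic counterpart of the inradius inequalities of Akopyan and Karasev [AK].

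### Method

Balitskiy, Mitrofanov and Polyanskii [BMP, §3] study Lagrangian products with two operations. They split the edges of a closed curve along facet normals. They then write the curve as an *interleaving*
$$\gamma(t)=\sum_i\gamma_i(\theta_i(t))$$
of simpler closed curves, where the clocks $\theta_i$ are nondecreasing and advance one at a time. Length is additive under interleaving.

We run this construction backwards, interleaving nearly optimal curves of the pieces $X_i$ to obtain a curve for $X$. For general convex bodies one must also control the symplectic area $A(\gamma)=\frac12\oint\omega(\gamma,d\gamma)$, which acquires cross terms:
$$A(\gamma)=\sum_iA(\gamma_i)+\sum_{i<j}\oint\omega\bigl(\gamma_i\circ\theta_i,\ d(\gamma_j\circ\theta_j)\bigr).\tag{3}$$
For Theorem B we interleave along Euler tours and show that the cross terms average to zero. For Theorem A we design a cover that forces a negative cross term.

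## 2. The counterexample

### 2.1. Proof of Theorem A

Define real functions $S,\mu,R,I$ on $\mathbb C^n$ by
$$S=|z_1|^2+|z_2|^2,\qquad \mu=|z_1|^2-|z_2|^2,\qquad R+iI=2z_1z_2 .$$
They satisfy $R^2+I^2=S^2-\mu^2$. For $0<\varepsilon<1$ put
$$D=\mu+\varepsilon^2R,\qquad \kappa=\sqrt{1+\varepsilon^4}.$$

**The cylinders.** Choose $p,q>0$ with $p^2-q^2=1$ and $2pq=\varepsilon^2$. Then $p^2+q^2=\kappa$. The real-linear maps
$$z\mapsto(pz_1\pm q\bar z_2,\ pz_2\pm q\bar z_1,\ z_3,\dots,z_n)$$
preserve $\sum_j dz_j\wedge d\bar z_j$, because the mixed terms cancel and $p^2-q^2=1$. Hence
$$Z_+=\{|pz_1+q\bar z_2|\le1\},\qquad Z_-=\{|pz_2-q\bar z_1|\le1\}$$
are linear symplectic images of $\{|z_1|\le1\}$. Expanding the squares gives
$$2|pz_1+q\bar z_2|^2=\kappa S+D,\qquad 2|pz_2-q\bar z_1|^2=\kappa S-D .$$
Therefore
$$Z_+\cup Z_-=\{\kappa S\le2+|D|\}.\tag{4}$$

**The flow.** For a real function $F$, let $V_F$ be the vector field $\dot z_j=-\frac i2\,\partial F/\partial\bar z_j$. This is the Hamiltonian vector field of a fixed constant multiple of $F$. The following fields have only two nonzero components:
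$$V_I=\tfrac12(\bar z_2,\bar z_1),\qquad V_R=-\tfrac i2(\bar z_2,\bar z_1),\qquad V_\mu=-\tfrac i2(z_1,-z_2).$$
The derivatives of our four functions along them are:

| | $S$ | $\mu$ | $R$ | $I$ |
|---|---|---|---|---|
| $V_I$ | $R$ | $0$ | $S$ | $0$ |
| $V_R$ | $-I$ | $0$ | $0$ | $-S$ |
| $V_\mu$ | $0$ | $0$ | $0$ | $0$ |

Take the Hamiltonian
$$G=\varepsilon\mu I+\tfrac12\varepsilon^3RI .$$
Then $V_G=\varepsilon I\,V_\mu+(\varepsilon\mu+\frac12\varepsilon^3R)V_I+\frac12\varepsilon^3I\,V_R$. Along $V_G$ the table gives
$$\dot\mu=0,\qquad \dot D=\varepsilon^3\bigl(\mu+\tfrac12\varepsilon^2R\bigr)S,\tag{5}$$
$$\dot S=\varepsilon\mu R+\tfrac12\varepsilon^3(R^2-I^2)=\varepsilon RD-\tfrac12\varepsilon^3(S^2-\mu^2).\tag{6}$$

Fix a smooth, compactly supported, radial function $\chi$ equal to $1$ on $\{|z|^2\le4\}$. Let $\Phi$ be the time-one map of $V_{\chi G}$, and let $X=\Phi(\{|z|^2\le2+\varepsilon^3\})$.

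**Convexity and symmetry.** As $\varepsilon\to0$ we have $\chi G\to0$ in $C^\infty$, with fixed compact support. Thus $\Phi^{\pm1}\to\mathrm{id}$ in $C^\infty$. For small $\varepsilon$, the function $|\Phi^{-1}(z)|^2$ therefore has positive definite Hessian everywhere, and its sublevel set $X$ is a smooth, strictly convex body.

Since $\chi G$ is even, $\Phi$ is odd, and so $X=-X$. The origin is interior to $X$ and to $Z_\pm$, so both sets $X\cap Z_\pm$ are convex bodies.

**The covering.** Consider a trajectory $z(t)$, $0\le t\le1$, with $|z(0)|^2\le2+\varepsilon^3$. For small $\varepsilon$, every such trajectory stays in $\{|z|^2\le3\}$. Thus (5) and (6) hold along it, and $S,|\mu|,|R|,|I|\le3$. We write $S(t)$ for $S(z(t))$, and similarly for the other functions. All implied constants below are absolute.

Suppose that $z(1)\notin Z_+\cup Z_-$, and put $d=|D(1)|\le6$. By (4),
$$\kappa S(1)>2+d.\tag{7}$$
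We have three estimates on $[0,1]$.

1. Since $\mu$ is constant, $|\mu|\le d+3\varepsilon^2$. Hence $\mu^2=O(d+\varepsilon^4)$.
2. By (5), $\dot D=O(\varepsilon^3d+\varepsilon^5)$. Hence $D(t)=O(d+\varepsilon^5)$.
3. By (6), $\dot S=O(\varepsilon)$. Together with (7), this gives $S(t)\ge2-O(\varepsilon)$.

Substituting these into the last expression in (6) yields
$$\dot S\le-2\varepsilon^3+O(\varepsilon d+\varepsilon^4).$$
Since $S(0)\le2+\varepsilon^3$ and $\kappa=1+O(\varepsilon^4)$, integration gives
$$\kappa S(1)\le2-\varepsilon^3+C\varepsilon(d+\varepsilon^3)$$
for an absolute constant $C$. Comparing with (7), we obtain
$$d+\varepsilon^3<C\varepsilon\,(d+\varepsilon^3).$$
This is impossible when $\varepsilon<1/C$. Hence $X\subset Z_+\cup Z_-$.

The statements about $c$ now follow from the axioms of a normalized capacity. ∎

### 2.2. How interleaving leads to the example

This subsection explains the construction and is not used in any proof.

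The outer normals of $Z_+$ and $Z_-$ are the velocities of the closed curves
$$\gamma_+(\alpha)=(-ipe^{i\alpha},\ iqe^{-i\alpha}),\qquad \gamma_-(\beta)=(-iqe^{-i\beta},\ -ipe^{i\beta}).$$
Each has area $\pi$. By (3), an interleaving of them, or a limit of interleavings, has area
$$2\pi-\varepsilon^2\oint\cos(\alpha+\beta)\,d\beta .$$
If the two clocks run at equal speeds, the cross term vanishes.

The covered body determines the appropriate ratio of speeds. Near $\partial Z_+\cap\partial Z_-$, its normal is approximately a positive combination of the two cylinder normals, and the speeds should be the coefficients of that combination. For the body $\{S-\varepsilon\mu R\le2\}\subset\mathbb C^2$, to first order,
$$\dot\alpha:\dot\beta=\bigl(1-2\varepsilon\cos(\alpha+\beta)\bigr):\bigl(1+2\varepsilon\cos(\alpha+\beta)\bigr).$$
With these speeds the cross term equals $-2\pi\varepsilon^3$, whatever the initial phases. The Hamiltonian $G$ turns this loss of area into a gain in capacity.

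## 3. Interleaving along Euler tours

### 3.1. Loops of affine functions

For a finite sequence of vectors put
$$A(u_1,\dots,u_m)=\tfrac12\sum_{k<l}\omega(u_k,u_l).$$
If $\sum_k u_k=0$, this is the symplectic area of the closed polygon with edges $u_k$, and it is invariant under cyclic shifts.

Suppose a sequence is cut into consecutive blocks $B_1,\dots,B_s$ with sums $b_1,\dots,b_s$. By bilinearity,
$$A(B_1B_2\cdots B_s)=A(b_1,\dots,b_s)+\sum_kA(B_k).\tag{8}$$

A *loop* is a finite sequence $\varphi=(\varphi_1,\dots,\varphi_m)$ of affine functions on $\mathbb R^{2n}$ whose sum is constant. Its *length* and *area* are
$$L(\varphi)=-\sum_k\varphi_k,\qquad A(\varphi)=A(\nabla\varphi_1,\dots,\nabla\varphi_m).$$
It is an *$X$-loop* if every $\varphi_k$ is nonpositive on $X$. We use Clarke's dual action principle [C] in the form
$$c_{\rm EHZ}(X)=\inf\Bigl\{\frac{L(\varphi)^2}{4A(\varphi)}:\ \varphi\text{ is an }X\text{-loop with }A(\varphi)>0\Bigr\}.\tag{9}$$

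To obtain (9) from the usual statement, translate $X$ so that $0\in\operatorname{int}X$, and let $h_X$ be its support function. By [HK, Remark 1.4], the number $1/(4c_{\rm EHZ}(X))$ is the supremum of the areas of closed Lipschitz curves $z:[0,1]\to\mathbb R^{2n}$ with $h_X(\dot z)\le1$. Polygonal approximation, reparametrization and scaling then show that $c_{\rm EHZ}(X)$ is the infimum of
$$\frac{\bigl(\sum_kh_X(u_k)\bigr)^2}{4A(u_1,\dots,u_m)}$$
over closed polygons of positive area. This is (9), because $\langle u,\cdot\rangle-h$ is nonpositive on $X$ exactly when $h\ge h_X(u)$.

We also use the following observation from [HK, §3].

**Splitting.** Replace one term of a loop by a block of terms with the same sum. The length is unchanged. By (8), the area changes by the area of the block, which changes sign when the block is reversed. So the block can be ordered so that the area of the loop does not decrease. Splitting a term into equal parts leaves the area unchanged.

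### 3.2. The averaging lemma

Let $\mathcal G$ be a finite, strongly connected directed multigraph in which each vertex $i$ has in-degree and out-degree $d_i\ge1$. Label the edges leaving $i$ as $e(i,k)$, for $k\in\mathbb Z/d_i$.

An *Euler tour* is a closed walk $(e_1,\dots,e_E)$, with a specified first edge, that uses every edge exactly once. Call it *compatible* if for every vertex $i$ there is $k_i\in\mathbb Z/d_i$ such that the edges leaving $i$ occur in the order
$$e(i,k_i),\ e(i,k_i+1),\ \dots,\ e(i,k_i+d_i-1).\tag{10}$$

**Lemma 1.** *Attach a vector $u(e)\in\mathbb R^{2n}$ to each edge, so that $\sum_ku(e(i,k))=0$ for every vertex $i$. Then compatible Euler tours exist, and the mean of $A(u(e_1),\dots,u(e_E))$ over all of them is*
$$A_*=\sum_iA\bigl(u(e(i,1)),\dots,u(e(i,d_i))\bigr).$$

*Proof.* Let $\mathcal T$ be the set of compatible tours. A tour $\tau\in\mathcal T$ is determined by its *data*: its initial vertex $r$ and the indices $(k_i)_i$ in (10). We claim that $(r,(k_i)_i)$ are the data of a tour if and only if the following holds.

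$(*)$ From any vertex, repeatedly following the edges $e(i,k_i-1)$, $i\ne r$, leads to $r$.

This is the last-exit criterion of van Aardenne-Ehrenfest and de Bruijn [AB], familiar from rotor-router walks [HL]. We include its proof.

In a tour, $e(i,k_i-1)$ is the last exit from $i$. If it leads to a vertex $j\ne r$, then the last exit from $j$ comes later. Following last exits must therefore reach $r$, which is $(*)$.

Conversely, assume $(*)$. Walk from $r$, using the outgoing edges at each vertex in the order (10), until the current vertex has no unused outgoing edge. Since in-degrees equal out-degrees, the walk stops at $r$. Call a vertex *exhausted* if all its outgoing edges have been used. Then $r$ is exhausted. As the walk is closed, all edges entering an exhausted vertex have also been used. So if $e(i,k_i-1)$ enters an exhausted vertex, then $i$ is exhausted. By $(*)$, every vertex is exhausted. This proves the claim.

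Strong connectivity provides a spanning tree directed towards $r$, so $\mathcal T\ne\varnothing$. The essential point is that *condition $(*)$ does not involve $k_r$*.

Choose maps $P_i:\mathbb Z/d_i\to\mathbb R^{2n}$ with $P_i(k+1)-P_i(k)=u(e(i,k))$. For a tour $\tau$ with data $(r,(k_i)_i)$, put
$$P(\tau)=\sum_iP_i(k_i).$$
Let $\sigma$ move the first edge of a tour to the end. It permutes $\mathcal T$. It increases $k_r$ by one and leaves the other indices unchanged. Hence $P(\tau),P(\sigma\tau),\dots,P(\sigma^{E-1}\tau)$ are the successive vertices of a closed polygon with edges $u(e_1),\dots,u(e_E)$. The area of this polygon is
$$A(\tau)=\sum_{s=0}^{E-1}f(\sigma^s\tau),\qquad f(\tau)=\tfrac12\,\omega\bigl(P(\tau),u(e(r,k_r))\bigr).$$

Write $f=f_0+f_1$, where
$$f_0(\tau)=\tfrac12\,\omega\bigl(P_r(k_r),u(e(r,k_r))\bigr),\qquad f_1(\tau)=\tfrac12\,\omega\Bigl(\sum_{i\ne r}P_i(k_i),\,u(e(r,k_r))\Bigr).$$
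Each edge is the first edge of exactly one shift of $\tau$. Hence $\sum_sf_0(\sigma^s\tau)=A_*$ for every $\tau$.

Now fix $r$ and $(k_i)_{i\ne r}$ satisfying $(*)$. Every value of $k_r$ gives a tour, and $\sum_{k_r}u(e(r,k_r))=0$. So $f_1$ sums to zero over these tours, and therefore over all of $\mathcal T$. Since $\sigma$ permutes $\mathcal T$,
$$\sum_{\tau\in\mathcal T}\bigl(A(\tau)-A_*\bigr)=E\sum_{\tau\in\mathcal T}f_1(\tau)=0.\qquad∎$$

## 4. Proof of Theorem B

In this section $c=c_{\rm EHZ}$.

Suppose a point $x\in X$ lies in no $X_i$. Then every vertex $i$ has an outgoing edge with $g_{ij}(x)>0$. These edges contain a directed cycle, contradicting (2). So the sets $X_i$ cover $X$.

**Step 0: two reductions.** The graph $\Gamma$ has a strongly connected component with no edges leaving it. Restricting to this component preserves the hypotheses and does not change the remaining sets $X_i$. We may therefore assume that $\Gamma$ is strongly connected.

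Next, replace every $g_{ij}$ by $g_{ij}-\eta$, with $\eta>0$. This preserves (2), and the enlarged bodies decrease to $X_i$ as $\eta\downarrow0$. By continuity of $c$, it suffices to treat the enlarged bodies. We may therefore assume Slater's condition: for each $i$, some interior point of $X$ satisfies $g_{ij}<0$ for all edges $i\to j$.

**Step 1: split the terms along the walls.** We use two kinds of labelled terms.

- A *free term* is an affine function that is nonpositive on $X$.
- A *wall term of type $i\to j$ and weight $a>0$* is a function $a\lambda$, where $\lambda$ is affine and $\lambda\le g_{ij}$.

Every affine function $\varphi$ that is nonpositive on $X_i$ is the sum of a free term and wall terms of types $i\to j$. To see this, let $x_*$ maximize $\varphi$ on $X_i$. The Kuhn–Tucker theorem under Slater's condition [R, §28] gives
$$\nabla\varphi=\nu+\sum_ja_j\xi_j,\qquad a_j\ge0,\qquad \xi_j\in\partial g_{ij}(x_*),\qquad a_jg_{ij}(x_*)=0,$$
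where $\langle\nu,x-x_*\rangle\le0$ for all $x\in X$. Put $\lambda_j(x)=g_{ij}(x_*)+\langle\xi_j,x-x_*\rangle$. Then $\lambda_j\le g_{ij}$, and for $x\in X$,
$$\varphi(x)-\sum_ja_j\lambda_j(x)=\varphi(x_*)+\langle\nu,x-x_*\rangle\le0 .$$

Fix $\delta>0$. Apply (9) to $X_i$, and split each term of a nearly optimal loop as above, without decreasing the area. This gives a loop $\gamma_i$ made of free terms and wall terms of types $i\to j$. Its length $L_i$ and area $A_i$ satisfy
$$A_i>0,\qquad \frac{L_i^2}{4A_i}<c(X_i)+\delta.\tag{11}$$

We may assume that all weights are rational and that every edge leaving $i$ occurs as a type in $\gamma_i$. Indeed, perturb the weights and append wall terms of small rational weight. Then append a free term $\langle v,\cdot\rangle-h_X(v)$, with $v$ chosen so that the gradients again sum to zero. As the perturbation tends to zero, so does $v$. Hence the strict inequalities (11) are preserved.

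**Step 2: balance the weights.** Let $a_{ij}$ be the total weight of the terms of type $i\to j$ in $\gamma_i$, with $a_{ij}=0$ for non-edges. These numbers are the rational transition rates of an irreducible Markov chain. Its stationary distribution consists of positive rational numbers $t_i$ such that
$$\sum_jt_ia_{ij}=\sum_jt_ja_{ji}\qquad\text{for all }i.$$
Multiplying all terms of a loop by a positive number does not change $L^2/A$. Multiply $\gamma_i$ by $t_i$, and then multiply all the loops by a common denominator of the weights. We may thus assume that (11) holds, that all weights are integers, and that
$$\sum_ja_{ij}=\sum_ja_{ji}\qquad\text{for all }i.\tag{12}$$
After a cyclic shift, each $\gamma_i$ ends with a wall term. The loops $\gamma_i$ are fixed from now on.

**Step 3: interleave.** Let $M$ be a large integer. In $M\gamma_i$, split each wall term $Ma\lambda$ into $Ma$ copies of $\lambda$, and call these copies *unit terms*. The resulting loop has length $ML_i$ and area $M^2A_i$. Cut it into blocks by cutting after every unit term.

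Form a multigraph $\mathcal G$ on the vertices of $\Gamma$, with one edge $i\to j$ for each unit term of type $i\to j$. It is strongly connected, and by (12) its in-degrees equal its out-degrees. The edges leaving $i$ inherit a cyclic order from $\gamma_i$. Attach to each edge the sum of the gradients in its block.

Lemma 1 gives a compatible Euler tour whose area is at least the mean. Let $\psi=(\psi_1,\dots,\psi_m)$ be the concatenation of the blocks in the order of this tour. Apply (8) to $\psi$ and to each of the split loops $M\gamma_i$. The same blocks occur on both sides, so
$$L(\psi)=M\sum_iL_i,\qquad A(\psi)\ge M^2\sum_iA_i.\tag{13}$$
The types of the unit terms of $\psi$, read in order, form a closed walk in $\Gamma$ starting at some vertex $r$.

**Step 4: erase cycles.** We convert $\psi$ into an $X$-loop $\psi'$. Read the terms of $\psi$ in order, keeping a stack of unit terms. After each step, the types on the stack will form a simple path from $r$ to the current vertex of the walk. The stack is initially empty.

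- If $\psi_k$ is a free term, put $\psi'_k=\psi_k$.
- If $\psi_k$ is a unit term and its edge extends the path to a simple path, push it onto the stack and put $\psi'_k=0$.
- Otherwise the edge of $\psi_k$, together with a final segment of the path, forms a directed cycle. Remove the terms of that segment from the stack, and let $\psi'_k$ be their sum plus $\psi_k$.

In the third case $\psi'_k\le0$ on $X$ by (2), because a unit term of type $i\to j$ is at most $g_{ij}$. The walk ends at $r$, so the stack is empty at the end. Therefore $\psi'$ is an $X$-loop, and $L(\psi')=L(\psi)$.

To compare the areas, let $z,z':[0,m]\to\mathbb R^{2n}$ be the closed piecewise linear curves with
$$z(k)=\sum_{l\le k}\nabla\psi_l,\qquad z'(k)=\sum_{l\le k}\nabla\psi'_l .$$
At integer times, $w=z-z'$ is the sum of the gradients on the stack. The stack holds at most $N-1$ terms, drawn from a finite set that does not depend on $M$. Hence $\max|w|=O(1)$ as $M\to\infty$.

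The Euclidean length of $z$ is $O(M)$. By the triangle inequality, $z'$ is no longer than $z$. Integration by parts now gives
$$A(\psi)-A(\psi')=\tfrac12\oint\omega(w,\ dz+dz')=O(M).\tag{14}$$

**Step 5: conclusion.** By (9), (13) and (14), for large $M$,
$$c(X)\le\frac{M^2\bigl(\sum_iL_i\bigr)^2}{4M^2\sum_iA_i-O(M)}.$$
Let $M\to\infty$, and then use the Cauchy–Schwarz inequality and (11):
$$c(X)\le\frac{\bigl(\sum_iL_i\bigr)^2}{4\sum_iA_i}\le\sum_i\frac{L_i^2}{4A_i}<\sum_ic(X_i)+N\delta .$$
Since $\delta>0$ was arbitrary, the theorem follows. ∎

## 5. Proof of Corollary C

**Regular partitions.** The full-dimensional cells cover $X$. Discarding the functions $\ell_i$ of the other cells therefore changes neither $\max_j\ell_j$ on $X$ nor the partition. If only one cell remains, there is nothing to prove. Otherwise apply Theorem B to the complete directed graph with $g_{ij}=\ell_j-\ell_i$. Every sum in (2) is zero.

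**At most three pieces.** A convex partition into two pieces is a hyperplane cut, and so is regular. For three pieces $X_1,X_2,X_3$, it suffices to show that either the partition is regular or some piece is the intersection of $X$ with a half-space. In the second case we apply the two-piece inequality twice.

By separation, choose nonconstant affine functions $f_{ij}=-f_{ji}$ with $f_{ij}\le0$ on $X_i$.

*Case 1: the three pieces have a common point $o\in\operatorname{int}X$.* The functions $f_{12},f_{23},f_{31}$ vanish at $o$. They are not simultaneously positive at any point of $X$, and hence, by homogeneity about $o$, at any point of $\mathbb R^{2n}$. By Gordan's alternative, some nontrivial nonnegative combination of them vanishes identically.

If all three coefficients are positive, we can rescale so that $f_{ij}=\ell_j-\ell_i$ for distinct affine functions $\ell_i$. Each $X_i$ then lies in the corresponding regular cell. Since the $X_i$ cover $X$, the two partitions coincide.

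If one coefficient vanishes, say that of $f_{23}$, then $f_{12}$ is a positive multiple of $f_{13}$. Hence $X_1=X\cap\{f_{12}\le0\}$.

*Case 2: there is no such point.* We use the lemma of Klee and Berge [Be]: three pairwise intersecting compact convex sets whose union is convex have a common point.

Suppose every two pieces met in $\operatorname{int}X$, and choose one meeting point for each pair. Applying the lemma to the intersections of the pieces with the convex hull of these three points would give a common point in $\operatorname{int}X$. So two of the pieces, say $X_2$ and $X_3$, are disjoint in $\operatorname{int}X$.

The connected set $\operatorname{int}X\cap\{f_{12}>0\}$ misses $X_1$ and meets $X_2$. It is therefore contained in $X_2$. Taking closures gives $X_2=X\cap\{f_{12}\ge0\}$. ∎

## 6. Remarks

In $\mathbb R^4$, the capacity $c_{\rm EHZ}$ of a convex body equals its cylindrical capacity [AEK]. It therefore also equals the displacement energy, which lies between the two. In that dimension, Theorem B and Corollary C hold for these capacities as well.

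Theorem A does not decide the special case of covers by products of planks with a fixed dual ball, considered in [AKP, §2], and it does not disprove Bang's conjecture. We also do not know whether (1) holds for $c_{\rm EHZ}$ for all non-regular convex partitions, or whether it holds for all convex covers up to an absolute constant factor.
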